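\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Maintheorem}{Main Theorem}
\newtheorem{T}{Theorem}[section]
\newtheorem{Proposition}[T]{Proposition}
\newtheorem{Lemma}[T]{Lemma}
\newtheorem{Definition}[T]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\size}{\operatorname{size}}

\begin{document}

\title[Finiteness of SRB measures]{Finiteness of SRB measures for typical maps with a positive Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
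For almost every $C^\infty$ map of a compact manifold and every $\lambda>0$, we show that finitely many ergodic SRB (physical) measures describe Lebesgue almost all points whose upper Lyapunov exponent exceeds $\lambda$. The dimension is arbitrary and critical points are allowed. Nothing is assumed about the other exponents, domination or recurrence. The number of measures is bounded, in probability, in terms of $\lambda$ and the derivatives of the map. We also prove that the upper exponent is a true limit almost everywhere on the set where it is positive.
\end{abstract}

\maketitle

\section{Introduction}

Keller \cite{Ke} showed that a non-flat interval map with negative Schwarzian derivative has an absolutely continuous invariant measure as soon as its upper Lyapunov exponent is positive almost everywhere. Alves, Bonatti and Viana \cite{ABV} found a version of this theorem in higher dimension, and Pinheiro \cite{Pi} reduced their expansion hypothesis to
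\begin{equation}\label{conorm}
\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log\|Df(f^jx)^{-1}\|^{-1}\ge\lambda>0 .
\end{equation}
Assuming also slow recurrence to the critical set, he obtained finitely many ergodic SRB measures whose basins have full volume. He deduced that the $\limsup$ in (\ref{conorm}) can be replaced by a $\liminf$.

Condition (\ref{conorm}) requires all directions to be expanded. Keller's hypothesis has a much weaker reading in higher dimension, namely that one direction is expanded:
\begin{equation}\label{norm}
\chi_f(x):=\limsup_{n\to\infty}\frac1n\log\|Df^n(x)\|>\lambda .
\end{equation}
Viana \cite{V} conjectured that non-zero exponents produce SRB measures, and Palis \cite{Pa} conjectured that a typical system has finitely many of them, describing almost every orbit. In the presence of (\ref{norm}), one therefore hopes for existence and finiteness together.

Condition (\ref{norm}) is known to suffice in low dimension. For $C^\infty$ surface diffeomorphisms this is due to Burguet \cite{Bu}; see also Buzzi, Crovisier and Sarig \cite{BCS2}. There, finiteness for each $\lambda$ follows from \cite{BCS1}. One-dimensional maps are treated by Delplanque \cite{De}. It cannot suffice in general: the map $(\theta,y)\mapsto(2\theta,y)$ of the torus has exponent $\log2$ everywhere and no physical measure. In arbitrary dimension, Ben Ovadia and Burguet \cite{BB} construct generalized $u$-Gibbs measures, which need not be physical. The finiteness theorems for partially hyperbolic systems in \cite{ABV,BV,CM,COSY} impose sign conditions along the center. The result closest to ours is Tsujii's \cite{Ts}. He proved finiteness for typical partially hyperbolic surface endomorphisms without a sign condition, and pointed out the difficulty of centers of higher dimension.

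Here we show that, for typical smooth maps in any dimension, the conclusions of Pinheiro's theorems on finiteness, basins and the $\limsup$ hold under (\ref{norm}) alone.

\subsection{Statement of results}
Let $M$ be a compact Riemannian manifold without boundary, of dimension $d\ge1$, with normalized volume $\leb$. The \emph{basin} of an invariant probability $\mu$ of a map $g$ is the set of points $x$ such that $\frac1n\sum_{j<n}\delta_{g^jx}\to\mu$ weakly. As in \cite{Pi,V}, we call $\mu$ an \emph{SRB} or \emph{physical} measure if its basin has positive volume.

In Section \ref{s.random} we construct a random $C^\infty$ diffeomorphism $h_\omega$ of $M$, where $\omega$ ranges over a probability space $(\Omega,\PP)$. Its values lie in a compact subset of any prescribed neighborhood of the identity, and they preserve volume if $d\ge2$. For a $C^\infty$ map $f:M\to M$ we put
$$g=g_\omega=f\circ h_\omega .$$
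The same $h_\omega$ serves for every $f$. A property that holds for every $f$ and almost every $\omega$ is thus prevalent in the sense of \cite{HSY}, with composition in place of addition. In particular it is $C^\infty$ dense among maps, among diffeomorphisms and, if $d\ge2$, among conservative diffeomorphisms.

\begin{Theorem}\label{t.finite}
Let $f:M\to M$ be any $C^\infty$ map. For almost every $\omega$ the following holds. For each $\lambda>0$, the map $g$ has a finite collection of ergodic SRB measures whose basins contain Lebesgue almost every point of $\{\chi_g>\lambda\}$. Moreover, $\frac1n\log\|Dg^n(x)\|$ converges for Lebesgue almost every $x$ with $\chi_g(x)>0$.
\end{Theorem}

We deduce this from a statement that holds on all smooth curves simultaneously. For a $C^\infty$ curve $\gamma:[0,1]\to M$, let
$$X_\lambda(\gamma)=\Big\{s:\ \limsup_{n\to\infty}\tfrac1n\log|(g^n\circ\gamma)'(s)|>\lambda\Big\}.$$

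\begin{Maintheorem}
Let $f:M\to M$ be any $C^\infty$ map. For almost every $\omega$ and every $\lambda>0$ there is a finite set $\cE_\lambda$ of ergodic SRB measures of $g$ with the following property. For every $C^\infty$ curve $\gamma$ and almost every $s\in X_\lambda(\gamma)$, the point $\gamma(s)$ lies in the basin of an element of $\cE_\lambda$, and the $\limsup$ above is a limit.
\end{Maintheorem}

The finiteness is uniform in the map.

\begin{Theorem}\label{t.uniform}
Given $\lambda,\delta>0$ and a family $\mathcal F$ of $C^\infty$ maps that is bounded in each $C^r$ norm, there is $N_0$ such that $\PP(\#\cE_\lambda\le N_0)\ge1-\delta$ for every $f\in\mathcal F$.
\end{Theorem}

\begin{Theorem}\label{t.cons}
For every $C^\infty$ map $f$, almost every $\omega$ and every $\lambda>0$:
\begin{enumerate}
\item if $\chi_g\ge\lambda$ almost everywhere, then $g$ has finitely many SRB measures, they are ergodic, and their basins have full volume;
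\item if $g$ preserves volume, then $\{\chi_g>\lambda\}$ is, mod $0$, a finite union of ergodic components;
\item if $g$ is a diffeomorphism, it has only finitely many ergodic measures with largest exponent above $\lambda$ and absolutely continuous conditionals on unstable manifolds. Each of them is physical, even if it has zero exponents.
\end{enumerate}
\end{Theorem}

So a typical map can have infinitely many chaotic attractors only if their exponents tend to zero. We do not exclude that possibility, and we say nothing about the set $\{\chi_g\le0\}$. These are the parts of Palis's finiteness conjecture that we leave open. Nor do we claim that the elements of $\cE_\lambda$ are absolutely continuous along unstable manifolds.

Let us describe the proof. Systems with absolutely continuous noise have finitely many physical measures \cite{Ar}. We show that a typical deterministic map cannot be told apart from a noisy one, provided the noise is inserted at a randomly chosen hyperbolic time of a tangent vector. The diffeomorphism $h_\omega$ is a composition of independent bumps at all scales. Resampling the bump through which an orbit passes acts on that orbit as noise. It hardly affects the distribution of orbits, because few of them pass through a given bump. The outcome is an equicontinuity property, uniform in time, of the map induced by hyperbolic times.

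Hyperbolic times and the idea of inducing on them come from \cite{ABV,Pi}. Section \ref{s.hyp} is a probabilistic form of the reparametrization of curves of Yomdin \cite{Yo} and Burguet \cite{Bu}. Lemma \ref{l.resample} adapts Chatterjee's method of exchangeable pairs \cite{Ch} and the stability argument of Bousquet and Elisseeff \cite{BE}. Proposition \ref{p.equi} plays the role of the asymptotic strong Feller property of Hairer and Mattingly \cite{HM}. Apart from standard facts, the proofs are self-contained.

\section{Hyperbolic Times}\label{s.hyp}

We embed $M$ isometrically in some $\RR^{d_0}$ and use Euclidean distances on $M$ and $TM$. Maps are extended to a neighborhood of $M$ by the nearest point projection. Fix $\lambda>0$ and a family of maps $g$ that is bounded in each $C^r$ norm. Choose $R\ge e^{1+\lambda}$ with $\|Dg\|\le R$ for all of them, and fix integers
\begin{equation}\label{constants}
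A_0\ge\frac{6\log R}{\lambda},\qquad r\ge2+\frac{60}{\lambda}(3A_0\log R+2).
\end{equation}
Then $a=2/(r-1)$ satisfies $a\log R\le\lambda/24$. Constants $C,c>0$ are uniform over the family.

\begin{Definition}
A curve $\gamma$ is \emph{bounded} on an interval $I$ if
$$\|\gamma'\|_I>0\quad\text{and}\quad|I|^{i-1}\|\gamma^{(i)}\|_I\le\tfrac1{10}\|\gamma'\|_I\quad(2\le i\le r),$$
where $\|\cdot\|_I$ is the supremum norm. We put $\size(\gamma|I)=|I|\,\|\gamma'\|_I$.
\end{Definition}

On such an interval $\gamma'$ varies by at most $\|\gamma'\|_I/10$. Hence $\gamma$ is bounded on every subinterval, and $|\gamma(s)-\gamma(s')|\ge0.9\,|s-s'|\,\|\gamma'\|_I$.

Write $\gamma_t=g^t\circ\gamma$. We say that $t$ is a \emph{hyperbolic time} for $s$ if $\gamma'_t(s)\ne0$ and
$$|\gamma_t'(s)|\ge e^{\lambda(t-t')/3}|\gamma'_{t'}(s)|\qquad\text{for all }0\le t'<t.$$

\begin{Lemma}\label{l.yomdin}
There is $C_r$, depending only on $r$ and $d_0$, with the following property. Let $u:[0,1]\to\RR^{d_0}$ satisfy $\|u^{(i)}\|\le1$ for $0\le i\le r-1$, and let $\delta>0$. Then for all $s$ with $u(s)\neq0$ outside a set of measure $C_r\delta$, every interval $I\ni s$ with $|I|\le\delta|u(s)|^a$ satisfies
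$$|I|^i\|u^{(i)}\|_I\le|u(s)|/10\qquad(1\le i\le r-1).$$
\end{Lemma}

\begin{proof}
Suppose that $\varrho>0$ satisfies
\begin{equation}\label{radius}
\varrho^{r-1}\le|u(s)|,\qquad|u^{(i)}(s)|\le\varrho^{-i}|u(s)|\quad(1\le i\le r-2).
\end{equation}
By Taylor's formula, $|u^{(i)}|\le e\varrho^{-i}|u(s)|$ within distance $\varrho$ of $s$, for $i\le r-1$. So the conclusion holds whenever $|I|\le\varrho/30$.

Let $0<\delta'\le1$. For $j\ge0$ put $\ell_j=e^{-(j+1)/(r-1)}$, and cut $[0,1]$ into equal intervals of length $\ell\in[\ell_j/2,\ell_j]$. On each of them, a Taylor polynomial $q$ of degree $r-2$ satisfies $|u^{(i)}-q^{(i)}|\le\ell^{r-1-i}$. Remove from the interval the points within $\delta'\ell_j\ell$ of a complex root of a non-zero coordinate of $q$. Summing over all intervals and all $j$, we remove a set of measure at most $2d_0r\delta'\sum_j\ell_j$.

Let $s$ be a remaining point, and choose $j$ with $e^{-j-1}<|u(s)|\le e^{-j}$. Factoring the coordinates of $q$ gives $|q^{(i)}(s)|\le(r/(\delta'\ell_j\ell))^i|q(s)|$. Since $\ell^{r-1}\le|u(s)|$, we obtain (\ref{radius}) with
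$$\varrho=\delta'\ell_j\ell/(3r)\ge\delta'|u(s)|^a/(6er).$$
Take $\delta'=180er\delta$. If this exceeds $1$, the statement is trivial for $C_r\geq 180er$.
\end{proof}

The next proposition replaces the hyperbolic pre-balls of \cite{ABV,Pi}. Expectations are taken with respect to Lebesgue measure on $[0,1]$.

\begin{Proposition}\label{p.hyp}
There are $\varepsilon\in(0,1)$ and $p\in\NN$ with the following property. Let $\gamma$ be bounded on $[0,1]$, with size at most $\varepsilon$. Then there are increasing partitions $\cP_t$ of $[0,1]$ into dyadic intervals and points, with $|\cP_{t+p}(s)|\le|\cP_t(s)|/2$, and functions $W_t\ge1$ with
$$\EE W_t^2\le2,\qquad\limsup_{N\to\infty}\frac1N\sum_{t<N}W_t\le2\quad\text{a.e.},$$
such that, if $t$ is a hyperbolic time for $s$ and $V=\cP_t(s)$, then:
\begin{enumerate}
\item $V$ is an interval, $\gamma_t$ is bounded on $V$, and $\size(\gamma_t|V)\le\varepsilon$;
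\item for $t'<t$ we have $\|\gamma'_{t'}\|_V\le Ce^{-\lambda(t-t')/3}\|\gamma_t'\|_V$, and the map $\gamma_t-\gamma_{t'}$ multiplies distances in $V$ by at least $c\|\gamma_t'\|_V$;
\item if $t\ge\frac8\lambda\log(\varepsilon/\size\gamma)$, then $\size(\gamma_t|V)\ge c\,W_t(s)^{-4}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose $p$ with $\lambda p\ge72$ and $(1+C_r)e^{-\lambda p/16}\le1/4$. Put $I_0=[0,1]$. If $\gamma'_{p(n+1)}(s)\ne0$, let $I_{n+1}(s)$ be the largest dyadic interval containing $s$, strictly contained in $I_n(s)$, on which $\gamma_{p(n+1)}$ is bounded and of size at most $\varepsilon$. Otherwise let $I_{n+1}(s)=\{s\}$. These sets form increasing partitions, which generate $\sigma$-algebras $\mathcal F_n$. Write $s_n=\size(\gamma_{pn}|I_n)$.

Rescale $I_n$ to unit length, and let $u=\gamma'_{p(n+1)}/(R^p\|\gamma'_{pn}\|_{I_n})$. In the derivatives of $g^p\circ\gamma_{pn}$, every term involving a higher derivative of $g^p$ is $O(s_n^2)$. So Lemma \ref{l.yomdin} applies to $u$ if $\varepsilon$ is small. Let $Z_n$ be the least $\zeta\ge0$ such that
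$$s_{n+1}\ge\tfrac1{10}\min\big\{\varepsilon,\ e^{-\zeta}s_nR^p\|u\|_{I_{n+1}}^{1+a}\big\},$$
and let $Z_n=0$ where $I_{n+1}$ is a point. This function is $\mathcal F_{n+1}$-measurable.

Take $s$ outside the exceptional set of Lemma \ref{l.yomdin} for $\delta=e^{-\zeta}$. By maximality, the dyadic parent of $I_{n+1}(s)$ either has relative length at least $\delta|u(s)|^a$, or carries a bounded curve of size greater than $\varepsilon$. In both cases $Z_n(s)\le\zeta$. Thus $Z_n>\zeta$ has conditional probability at most $C_re^{-\zeta}$, and
$$\EE(e^{Z_n/2}\mid\mathcal F_n)\le1+C_r.$$

Put $Y_0=0$ and $Y_{n+1}=\max\{0,Y_n+Z_n-\lambda p/8\}$. Then
$$\EE(e^{Y_{n+1}/2}\mid\mathcal F_n)\le1+\tfrac14e^{Y_n/2},\qquad\EE(e^{Y_{n+1}/4}\mid\mathcal F_n)\le1+\tfrac12e^{Y_n/4}.$$
Let $W_t=e^{Y_n/4}$, where $n=\lfloor t/p\rfloor$. The first inequality gives $\EE W_t^2\le2$. The second, with the strong law for $L^2$-bounded martingale differences, gives the bound on the averages.

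Write $l_n=\log(\varepsilon/s_n)$ and $X_n=\log(|\gamma'_{p(n+1)}(s)|/|\gamma'_{pn}(s)|)$. The definition of $Z_n$ gives
$$l_{n+1}\le3+\max\{0,\ l_n+Z_n-(1+a)X_n+ap\log R\}.$$
Suppose that $t$ is hyperbolic for $s$, and let $n=\lfloor t/p\rfloor$. For $k\le n$ we have $\sum_{i=k}^{n-1}X_i\ge\lambda p(n-k)/3-p\log R$. Iterating the inequality above, we find
$$l_n\le C+\max\Big\{l_0+\sum_{i=0}^{n-1}\big(Z_i-\tfrac{\lambda p}4\big),\ \max_{1\le k\le n}\sum_{i=k}^{n-1}\big(Z_i-\tfrac{\lambda p}4\big)\Big\}.$$
If $t\ge8l_0/\lambda$, this is at most $C+Y_n$, so $s_n\ge cW_t^{-4}$.

Define $\cP_t$ by cutting each interval $I_n$ into $2^q$ equal parts, where $q$ is a large constant. Let $t'\le t$ and $n'=\lfloor t'/p\rfloor$. As $\gamma_{pn'}$ is bounded on $I_{n'}\supset I_n$, for $1\le i\le r$ we have
$$|I_n|^{i-1}\|\gamma_{t'}^{(i)}\|_{I_n}\le C|\gamma'_{pn'}(s)|\le Ce^{-\lambda(t-t')/3}|\gamma'_t(s)|.$$
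This gives (1), if $q$ is large, and the first part of (2). It also shows that $\gamma_t'-\gamma_{t'}'$ varies on $V$ by at most $C2^{-q}|\gamma'_t(s)|$. Its norm at $s$ is at least $(1-e^{-\lambda/3})|\gamma'_t(s)|$ when $t'<t$, which gives the rest of (2). Finally $\size(\gamma_t|V)\ge0.9\cdot2^{-q}s_n$, which gives (3).
\end{proof}

\section{Random Diffeomorphisms and Resampling}\label{s.random}

\subsection{Bumps}
Let $\mathfrak g$ be the space of affine vector fields on $\RR^d$, taken divergence free if $d\ge2$. The corresponding group acts locally transitively on $\RR^d\times(\RR^d\setminus\{0\})$, the set of non-zero tangent vectors. Cut off each $w\in\mathfrak g$, linearly in $w$, to a field supported in $B(0,4)$ and equal to $w$ on $B(0,7/2)$. If $d\ge2$ we do this by cutting off a potential, so that the field remains divergence free. Let $\vartheta_w$ be its time-one map. For small $w$ it equals $\exp w$ on $B(0,3)$. We denote by $dw$ a probability on $\mathfrak g$ with a smooth compactly supported density.

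Fix a large $n_*$. For $n\ge n_*$ put $\eta=2^{-n}$, and choose a maximal $\eta$-separated set $\{z_b\}$ in $M$. Its labels $b$ are the \emph{bumps of generation $n$}. Put $S_b=B(z_b,5\eta)$; within one generation, these balls have bounded overlap. Let $\{\pi_b\}$ be a partition of unity with $\pi_b$ supported in $B(z_b,2\eta)$ and Lipschitz with constant $C/\eta$.

Take a volume-preserving chart centered at $z_b$ whose derivative at $z_b$ is an isometry, with bounds independent of $b$, and dilate it by $1/\eta$. Let $\tau_{b,w}$ be the diffeomorphism given by $\vartheta_{n^{-n}w}$ in this chart, and by the identity elsewhere. List the bumps $b_1,b_2,\dots$ by increasing generation, each generation being arranged in a bounded number of consecutive groups with disjoint supports. Let $\omega=(\omega_b)$ have independent coordinates of law $dw$, and set
$$h_\omega=\lim_{i\to\infty}\tau_{b_1,\omega_{b_1}}\circ\dots\circ\tau_{b_i,\omega_{b_i}}.$$
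Generation $n$ contributes a map at $C^l$ distance at most $C_l\,n^{-n}2^{nl}$ from the identity. These bounds are summable for each $l$. So the limit exists in $C^\infty$, depends continuously on $\omega$, and is as close to the identity as we wish if $n_*$ is large.

We write $\omega^{b,w}$ for $\omega$ with the coordinate $\omega_b$ replaced by $w$. The distance between measures is the total variation norm.

\begin{Lemma}\label{l.bump}
\begin{enumerate}
\item If $x\notin S_b$, then $g_\omega(x)$ and $Dg_\omega(x)$ do not depend on $\omega_b$.
\item For $v\in T_xM$, draw a bump $b$ of generation $n$ with probability $\pi_b(x)$, and draw $w$ with law $dw$. On any set $\{c\le|v|\le C\}$, the law of $(b,Dg_{\omega^{b,w}}v)$ is a Lipschitz function of $v$, with constant $O((2n)^n)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $g_{\omega^{b,w}}=H^-\circ\tau_{b,w}\circ H^+$, where $H^\pm$ do not depend on $w$. The map $H^+$ is uniformly bounded in $C^2$ and moves points by less than $\eta/10$. This gives (1).

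For (2) we may assume $|v-v'|<\eta/10$. The weights $\pi_b$ at the two base points differ in total by at most $C|v-v'|/\eta$. If $\pi_b(x)>0$, then in the dilated chart both $DH^+v$ and $DH^+v'$ are based in $B(0,3)$. One is the image of the other under an element $\phi$ of the affine group at distance at most $C|v-v'|/\eta$ from the identity. The laws of $\exp(n^{-n}w)$ and $\exp(n^{-n}w)\circ\phi$ differ by at most $Cn^n|v-v'|/\eta$. Applying $DH^-$ does not increase total variation.
\end{proof}

\subsection{The resampling inequality}
Let $b$ range over one generation and $q$ over a finite set $\cQ$. Given bounded measurable functions $\omega\mapsto\nu_\omega(b,q)\ge0$, put
$$\nu_\omega(q)=\sum_b\nu_\omega(b,q),\qquad\tilde\nu_\omega(q)=\sum_b\int\nu_{\omega^{b,w}}(b,q)\,dw .$$
Norms of vectors indexed by $\cQ$ are $\ell^1$ norms.

\begin{Lemma}\label{l.resample}
Let $H\ge1$ and $0<\theta<1$. Assume that for every $\omega$ we have $\|\nu_\omega\|\le1$ and
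\begin{enumerate}
\item[(a)] $\sum_b\int\big(\|\nu_{\omega^{b,w}}-\nu_\omega\|+\|\tilde\nu_{\omega^{b,w}}-\tilde\nu_\omega\|\big)\,dw\le H$;
\item[(b)] $\sum_q\sum_{b\in B(q)}\nu_\omega(b,q)\le\theta$, for any sets $B(q)$ of at most $2H^2/\theta^2$ bumps.
\end{enumerate}
Then $Z=\sum_q(\nu_\omega(q)-\tilde\nu_\omega(q))_+$ satisfies $\PP(Z\ge4\sqrt\theta)\le e^{-H}$.
\end{Lemma}

\begin{proof}
Put $\Lambda=H/\sqrt\theta$ and $\Phi=e^{\Lambda Z}$. Let $\varphi(q)=(\nu(q)-\tilde\nu(q))_+/\nu(q)\in[0,1]$, with $\varphi(q)=0$ if $\nu(q)=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\sum_q\varphi(\nu-\tilde\nu)=\sum_q\varphi^2\nu\ge Z^2 .
\end{equation}
A prime will denote evaluation at $\omega^{b,w}$. The exchange $(\omega,w)\mapsto(\omega^{b,w},\omega_b)$ preserves $\PP\times dw$, so
\begin{equation}\label{swap}
\EE\Big[\Phi\sum_q\varphi\tilde\nu\Big]=\EE\sum_{b,q}\nu(b,q)\int\Phi'\varphi'(q)\,dw .
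\end{equation}

Fix $\omega$, and put
$$\Delta(b,q)=\int\big(|\nu'(q)-\nu(q)|+|\tilde\nu'(q)-\tilde\nu(q)|\big)\,dw.$$
Call $(b,q)$ \emph{stable} if $\nu(q)>0$, $\Delta(b,q)\le\theta\nu(q)$ and $\sum_{q'}\Delta(b,q')\le\theta/\Lambda$. We have
$$\varphi'\ge\varphi-2\,\frac{|\nu'-\nu|+|\tilde\nu'-\tilde\nu|}{\nu},\qquad\Phi'\ge\Phi\,(1-\Lambda|Z'-Z|).$$
Hence $\int\Phi'\varphi'(q)\,dw\ge\Phi\,(\varphi(q)-3\theta)$ for every stable pair.

By (a), the $q$ with $\sum_b\Delta(b,q)>H\nu(q)/\theta$ have total $\nu$-mass at most $\theta$. Any other $q$ with $\nu(q)>0$ belongs to at most $H/\theta^2+H\Lambda/\theta\le2H^2/\theta^2$ unstable pairs. By (b), the unstable pairs therefore have total mass at most $2\theta$. Their contribution to (\ref{swap}) is non-negative, so
$$\EE\Big[\Phi\sum_q\varphi\tilde\nu\Big]\ge\EE\Big[\Phi\Big(\sum_q\varphi\nu-5\theta\Big)\Big].$$
With (\ref{cs}) this gives $\EE[(Z^2-5\theta)e^{\Lambda Z}]\le0$. The integrand is at least $11\theta e^{4H}$ on $\{Z\ge4\sqrt\theta\}$, and at least $-5\theta e^{3H}$ everywhere.
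\end{proof}

\section{The Induced Map and The Resampling Algorithm}

Fix $f$, and apply Section \ref{s.hyp} to the family $\{g_\omega\}$. Fix also a Lipschitz function $\psi$ on $M$ with $|\psi|\le\lambda/6$, a number $0<A\le A_0$ and an integer $z\ge1$. Constants may depend on these choices, but not on $\omega$. Define $G=G_\omega:TM\to TM$ by
$$Gv=e^{\psi(x)-\lambda/2}Dg(x)v\qquad(v\in T_xM).$$
Note that $|Gv|\le R|v|$. For $v$ in $\cA=\{1\le|v|<R\}$, let $x_t$ be the base point of $G^tv$, and put
$$T_j(v)=\min\{t\ge0:|G^tv|\ge R^j\},\qquad F^jv=R^{-j}G^{T_j}v\in\cA .$$
The times $T_j$, when finite, increase strictly, and $F^j$ is the $j$-th iterate of the induced map $F=F^1$. If $v$ is tangent to a curve, then each $T_j$ is a hyperbolic time. We say that $v$ is \emph{alive at $j$} if $T_i\le Ai$ for all $i\le j$.

For a unit vector $v$, let $m_v$ be the law of $R^Uv$, with $U$ uniform in $[0,1)$. For an immersed curve $\gamma$, let $m_\gamma$ be the average of $m_v$ over its unit tangent vectors, the parameter being uniformly distributed.

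For each $j\geq1$ choose a partition of unity $\{\xi_{j,q}\}_q$ on $\overline\cA$. We require bounded overlap, supports of diameter at most $\delta_j=\exp(-j^{1/10})$, Lipschitz constants at most $C/\delta_j$, and at most $C\delta_j^{-2d}$ elements. For a probability $m$ on $\cA$, define a vector $\sigma_j(m)$ by
$$\sigma_j(m)(t,q)=\int_{\{\text{alive at }j,\ T_j=t\}}\xi_{j,q}(F^jv)\,dm(v).$$
Finally, let $\cC(z)$ be the set of $C^\infty$ curves $\gamma:[0,1]\to M$ with $|\gamma'|\ge1/z$ and $\|\gamma^{(i)}\|\le z$ for $1\le i\le r$. This section is devoted to the following result.

\begin{Proposition}\label{p.equi}
For almost every $\omega$ and every $\delta>0$ there is $\delta'>0$ such that
$$\sup_{j\ge1}\|\sigma_j(m_\gamma)-\sigma_j(m_{\tilde\gamma})\|\le\delta$$
whenever $\gamma,\tilde\gamma\in\cC(z)$ and $\|\gamma-\tilde\gamma\|_{C^1}\le\delta'$. Outside a set of $\omega$ of arbitrarily small prescribed probability, $\delta'$ can be chosen independently of $\omega$ and uniformly for $f$ in a bounded family.
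\end{Proposition}

If $A<1$, no vector is alive at any $j\ge1$. So we assume $A\ge1$.

\subsection{A finite family of curves}
For unit vectors $v,v'$ we have
\begin{equation}\label{lip}
\|\sigma_j(m_v)-\sigma_j(m_{v'})\|\le Ce^jR^{3A_0j}|v-v'| .
\end{equation}
Indeed, for $t\le A_0j$ the chain rule gives $|G^tv-G^tv'|\le\Delta:=CR^{3A_0j}|v-v'|$. Outside a set of $U$ of measure $Cj\Delta$, the numbers $R^U|G^tv|$ and $R^U|G^tv'|$ lie on the same side of every $R^i$, $i\ge1$, for all these $t$. For such $U$, the vectors $R^Uv$ and $R^Uv'$ are either both alive at $j$ or both not. In the first case they have the same $T_j$, and their images under $F^j$ are $C\Delta$-close. This proves (\ref{lip}).

Let $h=2^{-\lfloor\lambda k/40\rfloor}$. Let $\cC_k$ consist of the restrictions of curves of $\cC(z)$ to dyadic intervals of length $h$, and let $\cM_k$ be the convex hull of $\{m_\gamma:\gamma\in\cC_k\}$. The sets $\cM_k$ increase with $k$ and contain $m_\gamma$ for every $\gamma\in\cC(z)$.

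Classify the curves of $\cC_k$ by their derivatives of orders $0,\dots,r-1$ at the left endpoint, rounded to precision $h^r$. Choose one curve in each class. We get a set $\cN_k\subset\cC_k$, independent of $\omega$, with $\#\cN_k\le e^{Ck}$. Corresponding unit tangent vectors of two curves in the same class are $Ch^{r-1}$-close. By (\ref{constants}) and (\ref{lip}), for large $k$ every $m\in\cM_k$ has an approximation $m^k$, a convex combination of the $m_\gamma$ with $\gamma\in\cN_k$, such that
\begin{equation}\label{net}
\|\sigma_j(m)-\sigma_j(m^k)\|\le1/k\qquad(j\le k).
\end{equation}

\subsection{Regular points}
Let $k$ be large and $k\le K\le k^2$. Put
\begin{gather*}
N=\lfloor AK\rfloor,\qquad\cJ=[k/4,k/2]\cap\NN,\qquad L=L_k=\lceil(\log\log k)^2\rceil,\\
n_i=\lceil(\log k)^2\rceil^{i+1},\qquad\eta_i=2^{-n_i}\qquad(0\le i\le L+1).
\end{gather*}
A quantity is \emph{negligible} if it is $O(k^{-l})$ for every $l$. Thus $\eta_0$ is negligible. So is $(2n_i)^{n_i}\eta_{i+1}^c$, for $i\le L$ and any fixed $c>0$. Note also that $n_{L+1}=k^{o(1)}$.

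Let $\gamma\in\cC_k$, reparametrized affinely by $[0,1]$. For large $k$ it is bounded, and $h/z\le\size\gamma\le\varepsilon$. So all of Proposition \ref{p.hyp} applies for $t\ge k/4$. Put $x_t=\gamma_t(s)$. We call $s$, and the vectors tangent to $\gamma$ at $s$, \emph{regular} if every hyperbolic time $t\in[k/4,N]$ satisfies
$$\size(\gamma_t|\cP_t(s))\ge\eta_0^{1/2}\qquad\text{and}\qquad|x_t-x_{t'}|>2\eta_0\ \text{ for all }t'<t .$$

\begin{Lemma}\label{l.regular}
The following hold for every $\omega$ and every $\gamma\in\cC_k$. Here $t$ ranges over the hyperbolic times in $[k/4,N]$.
\begin{enumerate}
\item The set of non-regular $s$ has negligible measure.
\item Given a ball of radius $\eta$, the regular $s$ for which some $x_t$ lies in it have measure at most $CN\eta/\eta_0^{1/2}$.
\item Let $S$ be a union of at most $k^{100}$ balls of radius $\eta_0$. The regular $s$ for which $x_t\in S$ for at least $k^{3/4}$ values of $t$ have measure at most $\exp(-k^{2/3})$.
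\end{enumerate}
\end{Lemma}

\begin{proof}
By Proposition \ref{p.hyp}(3) and Chebyshev's inequality, the condition on the size fails on a set of measure at most $CN\eta_0^{1/4}$. Call $V\in\cP_t$ \emph{large} if $\gamma_t$ is bounded on $V$ and of size at least $\eta_0^{1/2}$. In a large atom, the preimage under $\gamma_t$ of a ball of radius $\eta$ has relative measure at most $C\eta/\eta_0^{1/2}$. This gives (2). If $t$ is hyperbolic for some point of a large atom, Proposition \ref{p.hyp}(2) shows that $\{|x_t-x_{t'}|\le2\eta_0\}$ has relative measure at most $C\eta_0^{1/2}$ in it. Summing over $t$ and $t'$ gives (1).

For (3), select among the times in question $t_1<\dots<t_l$, with gaps at least $Cn_0$ and $l=\lfloor k^{0.7}\rfloor$. By Proposition \ref{p.hyp}(2), for $i<l$ the point $s$ belongs to the event $E_i$ that $\cP_{t_i}(s)$ is large and $\gamma_{t_i}(\cP_{t_{i+1}}(s))$ lies in the $\eta_0$-neighborhood of $S$. For fixed times, $E_i$ is $\cP_{t_{i+1}}$-measurable, and its conditional probability given $\cP_{t_i}$ is at most $Ck^{100}\eta_0^{1/2}$. The measure to be estimated is therefore at most $N^l(Ck^{100}\eta_0^{1/2})^{l-1}\le e^{-l}$.
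\end{proof}

\subsection{The algorithm}
The data are a curve $\gamma\in\cN_k$, a generation $n$, a probability distribution on the integers of $[k/4,K]$, and an output rule. None of them depends on $\omega$.

\begin{enumerate}
\item[\emph{Step 1.}] Draw $v$ with law $m_\gamma$ and, independently, an index $J$. Stop without output unless $v$ is alive at $J$.
\item[\emph{Step 2.}] Draw a bump $b$ of generation $n$ with probability $\pi_b(x_{T_J})$. Stop without output if $x_t\in S_b$ for some $t<T_J$.
\item[\emph{Step 3.}] In the \emph{plain run}, follow the orbit of $v$ under $G_\omega$ up to time $N$. In the \emph{noisy run}, do the same, except that the step from $T_J$ to $T_J+1$ uses $G_{\omega^{b,w}}$, with a fresh $w$ of law $dw$.
\item[\emph{Step 4.}] Apply the output rule, which returns an element of a finite set $\cQ$, or nothing. The rule may be random. It may depend only on $J$, on $b$, and on the trajectory in $TM$ up to its first return to $S_b$ after $T_J$, or up to time $N$ if there is no return.
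\end{enumerate}

Let $\nu_\omega(b,q)$ be the probability that the plain run draws $b$ and outputs $q$.

\begin{Lemma}\label{l.algorithm}
The number $\tilde\nu_\omega(q)$ is the probability that the noisy run outputs $q$. Hypothesis (a) of Lemma \ref{l.resample} holds with $H=k^3$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l.bump}(1), the orbits of $v$ for $\omega$ and for $\omega^{b,w}$ agree up to and including their first visit to $S_b$. So the event that $b$ is drawn and Step 2 is passed is the same for both parameters. On that event, the plain run for $\omega^{b,w}$ and the noisy run for $\omega$ with the value $w$ agree until the first return to $S_b$. This proves the first assertion.

Likewise, for any bump $b'$, the runs of either kind for $\omega$ and for $\omega^{b',w'}$ can be coupled to agree unless the trajectory for $\omega$ visits $S_{b'}$. A trajectory visits at most $C(N+1)$ of these balls. So the sum in (a) is at most $CN\le k^3$.
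\end{proof}

We shall apply Lemma \ref{l.resample} to at most $e^{Ck}$ instances of the algorithm for each $k$, covering all $K\in[k,k^2]$ and all $\gamma\in\cN_k$. Let $\Omega_k$ be the event that $Z<4\sqrt\theta$ in all these instances. For large $k$,
\begin{equation}\label{omega}
\PP(\Omega\setminus\Omega_k)\le e^{-k}.
\end{equation}

\subsection{Close returns}
Regularity prevents the point $x_{T_J}$ from being close to its past. The future is more delicate, since the orbit may come back during a long interval without hyperbolic times. We use the algorithm to show that such returns are costly. Say that $J$ \emph{returns} if $|x_t-x_{T_J}|\le10\eta_{L+1}$ for some $t\in(T_J,N]$.

\begin{Lemma}\label{l.returns}
Let $\omega\in\Omega_k$ and $\gamma\in\cN_k$. Outside a set of $m_\gamma$-measure $k^{-4}$, the vector $v$ is regular and, if it is alive at $K$, at most $Ak/L$ indices of $\cJ$ return.
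\end{Lemma}

\begin{proof}
Fix $J'\in[k/4,K]$ and $1\le i\le L$. Run the algorithm with the constant index $J'$ and the generation $n_i$. There is a single possible output. It is given when
$$|x_t-x_{T_J}|\le10\eta_{i+1}$$
for some $J\in[k/4,J']$ and some $t\in(T_{J'},N]$ not later than the first return to $S_b$. By Lemma \ref{l.regular}(1) and (2), hypothesis (b) holds with $\theta=k^{-20}$.

We claim that the noisy run gives the output with negligible probability. The law of the base points after time $T_{J'}$ depends only on $x_{T_{J'}}$. By Lemma \ref{l.bump}(2), it is Lipschitz in that point with constant $C(2n_i)^{n_i}$. Let $\varrho=\eta_{i+1}^{1/(2d)}$, and fix a $\varrho$-dense set of $C\varrho^{-d}$ points of $M$. Starting the noisy continuation from the nearest of these points changes the probability by a negligible amount. A continuation from a fixed point is independent of $v$ and has at most $N$ points. Summing over the starting points and using Lemma \ref{l.regular}(2), we bound the contribution of the regular $v$ by
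$$C\varrho^{-d}N^2\eta_{i+1}/\eta_0^{1/2},$$
which is negligible. This proves the claim.

Hence the plain run gives the output with probability at most $5k^{-10}$. A regular vector alive at $J'$ always passes Step 2, and $S_b\subset B(x_{T_{J'}},7\eta_i)$. Sum over $J'$ and $i$. Outside a set of measure $k^{-4}$, the vector $v$ is regular and, if alive at $K$, has the following property for all $k/4\le J\le J'\le K$ and $1\le i\le L$:
\begin{quote}
if $T_{J'}<t\le N$ and $|x_t-x_{T_J}|\le10\eta_{i+1}$, then $|x_{t'}-x_{T_{J'}}|\le10\eta_i$ for some $t'\in(T_{J'},t)$.
\end{quote}

Take such a $v$, alive at $K$, and suppose that $J\in\cJ$ returns at time $t$. Let $J,\dots,J+l-1$ be all the indices $J'\in[J,K]$ with $T_{J'}<t$. For each of them, apply the property first to $(J,J')$ with $i=L$, and then to $(J',J')$ with $i=L-1,\dots,1$. We obtain $L$ distinct times in $(T_{J'},t)$ at which the orbit is within $\eta_0$ of $x_{T_{J'}}$. By regularity the points $x_{T_{J'}}$ are more than $2\eta_0$ apart, so different $J'$ give different times. Therefore $lL\le t-T_J$.

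Since $t\le AK$ and $L$ is large, we have $J+l\le K$. So $T_{J+l}\ge t$, and
$$lL\le T_{J+l}-T_J\le A(J+l).$$
In particular $J+l\le k$. Now take the least index $J\in\cJ$ that returns, delete $[J,J+l)$, and repeat. The deleted intervals are disjoint and contain all indices of $\cJ$ that return. Their total length is at most $T_k/L\le Ak/L$.
\end{proof}

\subsection{Proof of Proposition \ref{p.equi}}
For two probabilities $m,m'$ on $\cA$, write $D_j=\|\sigma_j(m)-\sigma_j(m')\|$.

\begin{Lemma}\label{l.step}
Let $\omega\in\Omega_k$, and let $m,m'$ be convex combinations of the $m_\gamma$, $\gamma\in\cN_k$. Then for $k\le K\le k^2$,
\begin{equation}\label{step}
D_K\le(1+C/L_k)\max_{J\in\cJ}D_J+Ck^{-1/10}.
\end{equation}
\end{Lemma}

\begin{proof}
Put $\ell=\#\cJ-\lceil Ak/L\rceil$, so that $\#\cJ/\ell\le1+C/L$. Run the algorithm for $\gamma\in\cN_k$, with $J$ uniform in $\cJ$, the generation $n_{L+1}$, and the following rule.

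If the trajectory is not alive at $K$, output a symbol $\dagger$. Otherwise put $b_J=b$, and for each $J'>J$ in $\cJ$ draw an independent bump $b_{J'}$ with probabilities $\pi_{b_{J'}}(x_{T_{J'}})$. Call an index $J'\ge J$ \emph{free} if $x_t\notin S_{b_{J'}}$ for all $t\in(T_{J'},N]$. If $J$ is free and fewer than $\ell$ later indices of $\cJ$ are free, output $(T_K,q)$, where $q$ is drawn with probability $\xi_{K,q}(F^Kv)$. In all other cases output $\dagger$. In the noisy run, $T_j$ and $F^jv$ are read from the noisy trajectory.

The rule is admissible, because a return to $S_b$ forces the output $\dagger$. Also $\#\cQ\le\exp(Ck^{1/5})$.

We check hypothesis (b) with $\theta=k^{-1/5}$. In the plain run, each $v$ has a bounded number of possible outputs, whatever $J$ and the bumps are. Given sets $B(q)$, $q\in\cQ$, call $v$ exceptional if it is not regular or if, for some $q$, at least $k^{3/4}$ of its hyperbolic times in $[k/4,N]$ fall in $\bigcup_{b\in B(q)}S_b$. By Lemma \ref{l.regular}, the exceptional vectors have measure at most $\#\cQ\exp(-k^{2/3})$ plus a negligible amount. For any other $v$, the probability of drawing a bump of $B(q)$ and giving the output $q$, for some $q$, is at most $Ck^{3/4}/\#\cJ\le Ck^{-1/4}$. So (b) holds.

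Both runs give an output exactly when Step 2 is passed, so $\|\nu\|=\|\tilde\nu\|$. Thus on $\Omega_k$,
\begin{equation}\label{close}
\|\nu-\tilde\nu\|=2Z\le8k^{-1/10}.
\end{equation}

We now identify both sides, omitting the coordinate $\dagger$. In the plain run we may draw the bumps of all indices of $\cJ$ in advance. An index that does not return is free. By Lemma \ref{l.returns}, up to measure $k^{-4}$, a vector alive at $K$ has at least $\ell$ free indices. Exactly the last $\ell$ of them give an output other than $\dagger$. So $\nu$ is within $Ck^{-4}$ of $(\ell/\#\cJ)\,\sigma_K(m_\gamma)$.

In the noisy run, omitting the test in Step 2 changes the law by a negligible amount. Given $J$, $T_J=t$ and $F^Jv=v'$, the outputs other than $\dagger$ then have a sub-probability law $\Gamma_J(t,v')$, which does not depend on the past or on $\gamma$. It is a function of the law of $b$ and of the next vector. By Lemma \ref{l.bump}(2), $\Gamma_J$ is Lipschitz in $v'$ with constant $\exp(k^{o(1)})$. The product of this constant with $\delta_J$ is negligible. Choose $v_{J,q}\in\cA$ in the support of $\xi_{J,q}$. Then (\ref{close}) gives
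$$\Big\|\sigma_K(m_\gamma)-\frac1\ell\sum_{J\in\cJ}\sum_{t,q}\sigma_J(m_\gamma)(t,q)\,\Gamma_J(t,v_{J,q})\Big\|\le Ck^{-1/10}.$$
This estimate passes to convex combinations. Subtracting the estimates for $m$ and $m'$ gives (\ref{step}).
\end{proof}

By (\ref{omega}), almost every $\omega$ belongs to $\Omega_k$ for all $k\ge k_0$, with some $k_0$. We extend (\ref{step}) to all of $\cM_k$ in two stages.

First, by (\ref{net}), the inequality (\ref{step}) with $K=k$ holds for all $m,m'\in\cM_k$, with a larger constant $C$.

Second, let $m\in\cM_k$ and $m'=m^k$. Both measures belong to $\cM_K$ for every $K\ge k$, and $D_j\le1/k$ for $j\le k$. Starting from $K\le k^2$, apply the inequality of the first stage repeatedly. Each application at least halves the index, so after at most $1+\log_2k$ of them the index is at most $k$. Since $L_k\to\infty$, for large $k$ we get
$$\|\sigma_K(m)-\sigma_K(m^k)\|\le(1+C/L_k)^{1+\log_2k}\,Ck^{-1/10}\log k\le k^{-1/20}.$$

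Combining this with Lemma \ref{l.step}, we find that for all $m,m'\in\cM_k$,
$$\max_{j\le k^2}D_j\le(1+C/L_k)\max_{j\le k}D_j+3k^{-1/20}.$$
Iterate along $k,k^2,k^4,\dots$. The sum $\sum_i1/L_{k^{2^i}}$ is finite and tends to $0$ as $k\to\infty$. So for large $k\ge k_0$,
$$\sup_jD_j\le2\max_{j\le k}D_j+12k^{-1/20}.$$
Given $\delta$, fix such a $k$ with $12k^{-1/20}\le\delta/2$. By (\ref{lip}), we can then choose $\delta'$ so that the first term is at most $\delta/2$ for $m=m_\gamma$ and $m'=m_{\tilde\gamma}$. All constants are uniform for $f$ in a bounded family, so the last assertion of the proposition follows from (\ref{omega}). \qed

\section{Convergence of The Time Averages}

It suffices to treat rational $\lambda$. For each of them, fix a countable family of Lipschitz functions $\psi$ with $|\psi|\le\lambda/6$, containing $0$ and spanning a dense subspace of $C^0(M)$. From now on $\omega$ satisfies Proposition \ref{p.equi} for all these $\lambda$ and $\psi$, all rational $A\le A_0$ and all $z$.

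Let $\rho_k(v)=\|\sigma_k(m_v)\|$ and $\rho_k(\gamma)=\|\sigma_k(m_\gamma)\|$ be the probabilities of being alive at $k$. They decrease to limits $\rho_\infty$. The functions $\rho_k$ are equicontinuous on $\cC(z)$, which is totally bounded in $C^1$. Hence
\begin{equation}\label{uniform}
\rho_k\to\rho_\infty\quad\text{uniformly on }\cC(z).
\end{equation}
This is what allows us to pass from long stretches of expansion to expansion for all time.

Outside the zeros of its derivative, any curve is a countable union of bounded curves of size at most $\varepsilon$. Let $\gamma$ be such a curve. Let $v_t(s)$ be the unit tangent vector of $\gamma_t$ at $s$, and let $\gamma^{t,s}$ be the restriction of $\gamma_t$ to $\cP_t(s)$, reparametrized affinely by $[0,1]$. Below, $T_j$ stands for $T_j(R^Uv_0(s))$. Changing $U$ shifts the index by at most one, so the asymptotics of $T_j/j$ do not depend on $U$. Define
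$$\Delta_A(s)=\inf_k\ \limsup_{N\to\infty}\frac1N\int_0^1\#\{j:\ T_j<N,\ F^j(R^Uv_0)\text{ is alive at }k\}\,dU .$$

\begin{Lemma}\label{l.zeroone}
For each $\kappa>0$ there is $z$ such that, for almost every $s$ with $\Delta_A(s)\ge\kappa$:
\begin{enumerate}
\item for infinitely many $t$ we have $\gamma^{t,s}\in\cC(z)$ and $\rho_\infty(\gamma^{t,s})\ge\kappa/4$;
\item $\limsup_jT_j/j\le A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $T_j=t$, then $t$ is hyperbolic and $F^j(R^Uv_0)=R^{U'}v_t$, where $U'$ is the fractional part of $U+\log_R|G^tv_0|$. For fixed $t$, this $U'$ is uniformly distributed. So the integral in the definition of $\Delta_A$ is at most the sum of $\rho_k(v_t)$ over the hyperbolic times $t<N$.

The times with $W_t>8/\kappa$ have upper density at most $\kappa/4$. By Proposition \ref{p.hyp}, at every other sufficiently large hyperbolic time we have $\gamma^{t,s}\in\cC(z)$, with $z$ depending only on $\kappa$ and on the constants of Section \ref{s.hyp}. Let $1_t$ be the indicator of $\{\gamma^{t,s}\in\cC(z)\}$. Then for every $k$,
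$$\limsup_N\frac1N\sum_{t<N}1_t\,\rho_k(v_t)\ge3\kappa/4 .$$

The variable $1_t(\rho_k(v_t)-\rho_k(\gamma^{t,s}))$ has conditional expectation zero given $\cP_t$. As $\rho_k$ is continuous, this variable is uniformly close to its conditional expectation given $\cP_{t+l}$ when $l$ is large. The strong law for martingale differences, applied along progressions of step $l$, shows that its averages tend to $0$ almost everywhere. So for every $k$ there are infinitely many $t$ with $1_t=1$ and $\rho_k(\gamma^{t,s})\ge\kappa/2$. Now (1) follows from (\ref{uniform}).

If $R^Uv_t(s')$ is alive at all indices, for some $t$ and $U$, then $s'$ satisfies (2). By (1), the set where (2) holds therefore has relative measure at least $\kappa/4$ in $\cP_t(s)$ for infinitely many $t$. By the martingale convergence theorem, it contains almost every such $s$.
\end{proof}

\begin{Proposition}\label{p.limit}
For almost every $s\in X_\lambda(\gamma)$, the sequence $\frac1t\log|\gamma_t'(s)|$ converges, and $\gamma(s)$ lies in the basin of an ergodic measure $e(s)$. Moreover, $\Delta_{A_0}(s)\ge1/A_0$.
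\end{Proposition}

\begin{proof}
Fix $\psi$. Put $u_t=\log_R|G^tv_0(s)|$ and $\beta=\limsup_tu_t/t$. On $X_\lambda(\gamma)$ we have $\beta\ge\lambda/(3\log R)\ge2/A_0$.

\emph{Convergence.} Let $A\in(1/\beta,A_0]$ be rational. For infinitely many $N$, at least $(\beta-o(1))N$ indices $j$ satisfy $T_j<N$. Scan these indices from left to right. If $F^j(R^Uv_0)$ is alive at $k$, call $j$ a \emph{survivor} and pass to $j+1$. Otherwise there is $l\le k$ with $T_{j+l}-T_j>Al$; call $[j,j+l)$ a \emph{block} and pass to $j+l$. The blocks contain at most $N/A+k$ of our indices. Hence $\Delta_A\ge\beta-1/A>0$, which in particular gives the last assertion.

By Lemma \ref{l.zeroone}, $\limsup T_j/j\le A$. Since $\liminf T_j/j\ge1/\beta$, we conclude that $T_j/j\to1/\beta$. For $T_j\le t<T_{j+1}$ we have $j-(T_{j+1}-t)\le u_t\le j+1$. So $u_t/t\to\beta$.

For $\psi=0$ this is the convergence of the exponent. The sequences $u_t$ for $\psi$ and for $0$ differ by the Birkhoff sum of $\psi$ divided by $\log R$. So the empirical measures of $\gamma(s)$ converge to an invariant measure $e(s)$.

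\emph{Ergodicity.} We claim that
\begin{equation}\label{window}
\lim_{n\to\infty}\ \limsup_{N\to\infty}\frac1N\sum_{t<N}\Big|\frac{u_{t+n}-u_t}{n}-\beta\Big|=0 .
\end{equation}
Take a rational $A\in(0,1/\beta)$ and $\delta>0$. By Lemma \ref{l.zeroone}, $\Delta_A(s)=0$. So we can fix $k$ such that the number $E$ of survivors with $T_j<N$ has mean, over $U$, at most $\delta N$ for large $N$.

There are $\beta N+o(N)$ indices with $T_j<N$. Hence the excesses $T_{j+l}-T_j-Al$ of the blocks add up to at most $(1-A\beta)N+AE+o(N)$. A gap $(T_j,T_{j+1})$ longer than $2Ak$ lies in a block, and we may take $l$ minimal in each block. Then that gap is the last one of its block, and its length is at most twice the excess. So at most $2(1-A\beta)N+2AE+o(N)$ times $t<N$ lie in such gaps. For these times we use the bound $u_{t+n}-u_t\le n$.

Any other $t$ is followed within $2Ak$ steps by some $T_j$. Counting the indices $j$ with $T_j\in[t,t+n]$ gives
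$$u_{t+n}-u_t\le n/A+E(t,n)+C_k,$$
where $E(t,n)$ is the number of survivors among them. Averaging over $t$ and $U$, we get
\begin{multline*}
\limsup_n\ \limsup_N\frac1N\sum_{t<N}\Big(\frac{u_{t+n}-u_t}{n}-\beta\Big)_+\\
\le(1/A-\beta)+\delta+2(1-A\beta)+2A\delta .
\end{multline*}
The right side can be made arbitrarily small. Without the positive part, the averages tend to $0$, because $u_t/t\to\beta$. This proves (\ref{window}).

Applying (\ref{window}) to $\psi$ and to $0$, we see that $\frac1n\sum_{i<n}\psi\circ g^i$ converges to a constant in $L^1(e(s))$. As this holds for every $\psi$ in our family, $e(s)$ is ergodic.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $\cE_\lambda$ be the set of ergodic measures $\mu$ with the following property: for each weak neighborhood $\mathcal U$ of $\mu$, there is a curve $\gamma$ such that $e(s)\in\mathcal U$ on a subset of $X_\lambda(\gamma)$ of positive measure. Almost every value of a measurable function lies in the support of its distribution. So, on every curve, $e(s)\in\cE_\lambda$ for almost every $s\in X_\lambda(\gamma)$. It remains to show that $\cE_\lambda$ is finite and consists of physical measures.

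Take $\psi=0$, $A=A_0$ and $\delta=1/(20A_0)$. Let $z$ be given by Lemma \ref{l.zeroone} for $\kappa=1/A_0$. Let $\delta'$ be given by Proposition \ref{p.equi} for $\delta/2$ and the class $\cC(z+1)$. Cover $\cC(z)$ by $N_0$ sets of $C^1$ diameter at most $\delta'$. For a Lipschitz function $\Theta:M\to[0,1]$, put
$$a_n(\gamma)=\frac1n\sum_{j=1}^n\int_{\{\text{alive at }j\}}\Theta(x_{T_j})\,dm_\gamma .$$
Since $\delta_j\to0$, any two $\delta'$-close curves of $\cC(z+1)$ satisfy
\begin{equation}\label{an}
\limsup_n|a_n(\gamma)-a_n(\tilde\gamma)|\le\delta/2 .
\end{equation}
We shall also use that, along any orbit and for any function $\phi\ge0$,
\begin{equation}\label{sub}
\frac1n\sum_{j\le n,\ \text{alive at }j}\phi(x_{T_j})\le\frac1n\sum_{t\le A_0n}\phi(x_t).
\end{equation}

Suppose that $\cE_\lambda$ contains distinct measures $\mu_0,\dots,\mu_{N_0}$. They are mutually singular. So there are Lipschitz functions $\Theta_i:M\to[0,1]$ such that $\mu_i$ belongs to the open set
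$$\mathcal U_i=\Big\{\mu:\ \int(1-\Theta_i)\,d\mu<\frac\delta{A_0},\quad\int\Theta_{i'}\,d\mu<\frac\delta{A_0}\ \text{ for }i'\ne i\Big\}.$$
By Proposition \ref{p.limit}, Lemma \ref{l.zeroone}(1) and the martingale convergence theorem, there is a curve $\gamma^i\in\cC(z)$ with two properties. First, $\rho_\infty(\gamma^i)\ge5\delta$. Second, outside a set of parameters of measure $\delta$, its points lie in basins of measures belonging to $\mathcal U_i$.

Two of these curves, $\gamma^i$ and $\gamma^{i'}$, are $\delta'$-close. Take $\Theta=\Theta_i$. Applying (\ref{sub}) to $1-\Theta$ and to $\Theta$, we obtain
\begin{equation}\label{gap}
\liminf_na_n(\gamma^i)\ge3\delta,\qquad\limsup_na_n(\gamma^{i'})\le2\delta .
\end{equation}
This contradicts (\ref{an}). Hence $\#\cE_\lambda\le N_0$.

Finally, let $\mu\in\cE_\lambda$. We now know that $\cE_{\lambda/2}$ is finite. Choose $\Theta$ so that the integral of $1-\Theta$ for $\mu$, and the integrals of $\Theta$ for the other elements of $\cE_{\lambda/2}$, are less than $\delta/A_0$. As in (\ref{gap}), some $\gamma\in\cC(z)$ has $\liminf a_n(\gamma)\ge3\delta$. By (\ref{an}), every smooth curve $\tilde\gamma$ sufficiently $C^r$-close to $\gamma$ has $\liminf a_n(\tilde\gamma)\ge5\delta/2$.

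A tangent vector that is alive at all indices has exponent greater than $\lambda/2$. So almost every such vector is based in the basin of an element of $\cE_{\lambda/2}$. If $\tilde\gamma$ met the basin of $\mu$ in a null set, (\ref{sub}) would give $\limsup a_n(\tilde\gamma)\le\delta$, a contradiction. Thus every curve near $\gamma$ meets the basin of $\mu$ in a set of positive length. Moving $\gamma$ by the flows of finitely many vector fields that span $TM$, and using Fubini's theorem, we conclude that this basin has positive volume. \qed

\subsection{Proof of Theorem \ref{t.finite}}
In a chart, $\|Dg^n(x)\|$ is comparable to the largest of the norms of the images of the $d$ coordinate vectors. So $\chi_g(x)$ is the upper exponent of one of these vectors. Apply the Main Theorem to all coordinate segments, and use Fubini's theorem. Almost every $x$ with $\chi_g(x)>\lambda$ then lies in the basin of an element of $\cE_\lambda$, and has a vector whose exponent exists as a limit and equals $\chi_g(x)$. This also gives $\liminf\frac1n\log\|Dg^n(x)\|=\chi_g(x)$. Letting $\lambda$ tend to $0$ along a sequence completes the proof. \qed

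\subsection{Proof of Theorem \ref{t.uniform}}
The maps $f\circ h_\omega$ with $f\in\mathcal F$ form a family bounded in each $C^r$ norm. So the constants $R$, $A_0$, $r$ and $z$ can be chosen independently of $f$. By the last assertion of Proposition \ref{p.equi}, so can $\delta'$, outside a set of $\omega$ of the prescribed probability. The covering number $N_0$ in the proof of the Main Theorem depends only on $M$, $r$, $z$ and $\delta'$. \qed

\subsection{Proof of Theorem \ref{t.cons}}
Item (1) is Theorem \ref{t.finite} applied with $\lambda/2$. For (2), the limit of the empirical measures of $x$ is the ergodic component of volume at $x$. On the invariant set $\{\chi_g>\lambda\}$ it takes finitely many values mod $0$.

For (3), let $\mu$ be one of the measures in question. Its unstable manifolds are $C^\infty$ \cite{Ru}. One of them contains a set of positive leaf volume whose points lie in the basin of $\mu$ and have a vector tangent to the leaf with exponent above $\lambda$. Using coordinate segments in this leaf, we find a curve $\gamma$ such that $\gamma(s)$ lies in the basin of $\mu$ for a subset of $X_\lambda(\gamma)$ of positive measure. By the Main Theorem, $\mu\in\cE_\lambda$. \qed

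\begin{thebibliography}{COSY}

\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).

\bibitem[Ar]{Ar} V. Ara\'ujo, \emph{Attractors and time averages for random maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000).

\bibitem[BB]{BB} S. Ben Ovadia, D. Burguet, \emph{Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms}, arXiv:2506.18238.

\bibitem[BV]{BV} C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. 115 (2000).

\bibitem[BE]{BE} O. Bousquet, A. Elisseeff, \emph{Stability and generalization}, J. Mach. Learn. Res. 2 (2002).

\bibitem[Bu]{Bu} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).

\bibitem[BCS1]{BCS1} J. Buzzi, S. Crovisier, O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

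\bibitem[BCS2]{BCS2} J. Buzzi, S. Crovisier, O. Sarig, \emph{Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms}, arXiv:2201.03165.

\bibitem[CM]{CM} Y. Cao, Z. Mi, \emph{Physical measures for partially hyperbolic systems with $u$-definite subbundles}, arXiv:2610.24743.

\bibitem[COSY]{COSY} P. D. Carrasco, D. Obata, R. Saghin, J. Yang, \emph{Expanding on average diffeomorphisms}, arXiv:2610.25559.

\bibitem[Ch]{Ch} S. Chatterjee, \emph{Stein's method for concentration inequalities}, Probab. Theory Related Fields 138 (2007).

\bibitem[De]{De} A. Delplanque, \emph{Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps}, arXiv:2410.23021.

\bibitem[HM]{HM} M. Hairer, J. C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).

\bibitem[HSY]{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

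\bibitem[Ke]{Ke} G. Keller, \emph{Exponents, attractors and Hopf decompositions for interval maps}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[Pa]{Pa} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).

\bibitem[Pi]{Pi} V. Pinheiro, \emph{Sinai--Ruelle--Bowen measures for weakly expanding maps}, Nonlinearity 19 (2006).

\bibitem[Ru]{Ru} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).

\bibitem[Ts]{Ts} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

\bibitem[V]{V} M. Viana, \emph{Dynamics: a probabilistic and geometric perspective}, Proceedings of the ICM (Berlin, 1998), Doc. Math., Extra Vol. I.

\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

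\end{document}
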